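\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}

\title{The Hilbert scheme of at most 35 points on a smooth threefold is irreducible}
\author{Claude}
\date{Autonomous unpublished manuscript}

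\begin{document}

\begin{abstract}
We prove that, in characteristic zero, every zero-dimensional subscheme of degree at most $35$ of a smooth threefold is a limit of distinct points. This was known up to degree $11$, and it fails in degree $78$. We show that a nonsmoothable ideal of least degree moves in a large family and lies very close to its integral closure. A count of linear syzygies shows that these two properties are incompatible in low degree. No computer calculations are used.
\end{abstract}

\maketitle

\section{Introduction}

Which zero-dimensional schemes are smoothable, that is, flat limits of distinct points? In embedding dimension at most two, all of them are \cite{Fog}. In embedding dimension four, the first failure occurs in degree $8$ \cite{IE,CEVV}. Erman and Velasco used a syzygetic invariant to show that in every embedding dimension $d\geq4$ the first failure occurs in degree $d+4$ \cite[Thm.~1.3]{EV}. Embedding dimension three is the only case in which the first failure has not been located.

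Let $H_n$ be the Hilbert scheme of $n$ points in $\A^3$. Iarrobino proved that $H_n$ is reducible for $n\geq78$ \cite{Iar72,Iar84}. Irreducibility was proved for $n\leq7$ in \cite{Maz}, for $n=8$ in \cite{CEVV}, for $n\leq10$ in \cite{HJ} using the results of \cite{Siv12} on commuting matrices, and for $n=11$ in \cite{DJNT}. Finding the first reducible $H_n$ is Problem V of \cite{Jel}. The bounds $12\leq n\leq78$ are still the ones reported in \cite{Siv26}.

\subsection{Smoothability in embedding dimension three}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth irreducible quasi-projective threefold over an algebraically closed field of characteristic zero. For $n\leq35$, the Hilbert scheme of $n$ points on $X$ is irreducible. Equivalently, every zero-dimensional subscheme of $X$ of degree at most $35$ is smoothable.
\end{theorem}

Thus the first reducible $H_n$ has $36\leq n\leq78$. We do not determine its exact value; see Remark~\ref{rem:limit}.

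\subsection{Minimal nonsmoothable schemes}

The earlier proofs construct deformations for one Hilbert function or Jordan type at a time. We instead study a minimal counterexample. The following theorem applies to the first reducible $H_n$, whatever $n$ is.

\begin{theorem}\label{thm:minimal}
Let $n$ be the least integer for which $H_n$ is reducible, and let $Z$ be a nonsmoothable component. A very general point of $Z$ is, up to translation, an ideal $I$ primary to the maximal ideal $\m$ of the origin. Let $t=\dim(I:\m)/I$, let $J$ be the integral closure of $I$, and let $d$ be the colength of $J$. Then:
\begin{enumerate}
\item $\dim Z\geq3n-2t-1$;
\item $(I:\m)\subseteq J$;
\item $\cJ(J)\cdot J\subseteq I$, where $\cJ(J)$ is the multiplier ideal, and $\m^{\lfloor d/10\rfloor}\subseteq\cJ(J)$.
\end{enumerate}
\end{theorem}

Part (1) adapts to threefolds the count of equations on nested Hilbert schemes which was used for surfaces in \cite{ES,EL}. Part (3) combines linkage, whose effect on $H_n$ is studied in \cite{JRS}, with the classical relation between conductors and adjoint ideals (cf.\ \cite{Lip}).

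To deduce Theorem~\ref{thm:main} we bound $\dim Z$ from above. Integrally closed ideals depend on few parameters. In the main cases, part (3) shows that $J/I$ is killed by $\m^2$. Its parameters are then controlled by the linear syzygies of its inverse system, in the spirit of the regularity two schemes of \cite{EV} and the two-step ideals of \cite{GGGL,Siv26}.

\subsection{A further result}

\begin{cor}\label{cor:ci}
With $X$ as in Theorem~\ref{thm:main}, every subscheme of a zero-dimensional local complete intersection of degree at most $71$ in $X$ is smoothable.
\end{cor}

For example, every subscheme of a complete intersection of three quartics in $\PP^3$ is smoothable.

\subsection{Outline of paper}

We fix notation in \S\ref{sec:back} and prove Theorem~\ref{thm:minimal} in \S\ref{sec:min}. We count the parameters of $J$ in \S\ref{sec:J}, and those of $I$ inside $J$ in \S\ref{sec:syz}. The counts are compared in \S\ref{sec:proof}.

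\section{Background and Notation}\label{sec:back}

Smoothability does not depend on the embedding (see \cite[\S1]{DJNT}), and $H_n$ is defined over $\mathbb Q$. So we may take $X=\A^3_\C$. Let $(S,\m)$ be the local ring at the origin, completed when convenient. For an $\m$-primary ideal $\fa$, we write $\deg\fa$ for its colength, $\mu(\fa)$ for its number of generators, and $\mult\fa$ for its Hilbert--Samuel multiplicity.

\subsection{Counting parameters}

Let $a,b$ be complex points of varieties defined over $\Qb$, for instance ideals or subspaces. Write $\dim(a\mid b)$ for the transcendence degree of $\Qb(a,b)$ over $\Qb(b)$, and $\dim(a)$ for that of $\Qb(a)$ over $\Qb$. These numbers are additive in towers. If $a$ lies on a scheme defined over the algebraic closure of $\Qb(b)$, then $\dim(a\mid b)$ is at most the dimension of the tangent space to that scheme at $a$.

A \emph{general} auxiliary choice means one that is generic over everything chosen before. In particular, the linear coordinates $x,y,z$ are general, and fixing them does not change any parameter count.

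\subsection{Plane sections and initial ideals}\label{subsec:gin}

Let $\fa$ have order $s$. Let $\fa_H\subseteq\C[[x,y]]$ be its restriction to $z=0$, and put $c=c(\fa)=\deg\fa_H$. The kernel of $\fa/z\fa\to\fa_H$ is $(\fa:z)/\fa$, which has length $c$. With the Hilbert--Burch theorem, this gives
\begin{equation}\label{eq:mu}
\mu(\fa)\leq c+\mu(\fa_H)\leq c+s+1.
\end{equation}

The initial monomial of a series is the one with least $z$-exponent, ties being broken by least degree and then by least $y$-exponent. The generic initial ideal $\init\fa$ is Borel-fixed; the proof in \cite[\S15.9]{Eis} applies to subspaces of $S/\m^N$.

Write the standard monomials as $x^iy^jz^l$ with $l<h(i,j)$. The pairs with $h(i,j)>0$ are the standard monomials of $\fa_H$. They are given by $j<\lambda_i$ for a strict partition $\lambda_0>\dots>\lambda_{s-1}>0$ of $c$. Borel-fixedness gives $h(i,j)\geq\lambda_i-j$, so
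\[
\deg\fa\geq T(\lambda):=\sum_i\binom{\lambda_i+1}{2}.
\]
The least value of $T(\lambda)$ increases with $c$, and the values we need are as follows.
\begin{equation}\label{tab:T}
\begin{array}{c|cccccccccc}
c&6&7&8&9&10&11&12&13&14&15\\\hline
s=2&13&16&21&25&31&36\\
s=3&10&14&17&19&24&28&31&37\\
s=4&&&&&20&25&29&32&34&40
\end{array}
\end{equation}

\subsection{Integral closure, multiplier ideals and linkage}

We use the following facts from \cite{HS}. Three general elements of an $\m$-primary ideal generate a reduction, and the fiber cone has dimension three. Integral dependence can be tested on arcs. Two nested $\m$-primary ideals of equal multiplicity have the same integral closure (Rees).

If $J$ is integrally closed, then $v(z)=v(\m)$ for each of its Rees valuations $v$. Hence
\begin{equation}\label{eq:full}
(J:z)=(J:\m),\qquad(\m J:z)=J.
\end{equation}

If $\pi$ is a log resolution of $\fa$ with $\fa\cO=\cO(-D)$, then the multiplier ideal is $\cJ(\fa)=\pi_*\cO(K_\pi-D)$. It depends only on the integral closure of $\fa$. See \cite[Ch.~9]{Laz}.

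If $Q\subseteq\fa$ is a complete intersection, then $\deg(Q:\fa)=\deg Q-\deg\fa$. Moreover, $\fa$ is smoothable if and only if $Q:\fa$ is (cf.\ \cite[\S5]{JRS}). Indeed, general lifts of the generators of $Q$ to the ideal of a smoothing of $\fa$ define a smoothing of $Q$, and the residual family is flat.

\section{Minimal nonsmoothable ideals}\label{sec:min}

From now on, $n$ and $Z$ are as in Theorem~\ref{thm:minimal}. Every scheme of smaller degree is smoothable, so every point of $Z$ is supported at a single point. Let $Y\subseteq Z$ be the locus supported at the origin, and let $I$ be a point of $Y$ that is generic over $\Qb$. Then $I$ lies on no other component of $H_n$, and $\dim(I)=\dim Z-3$.

\begin{proof}[Proof of Theorem~\ref{thm:minimal}(1)]
Let $I'=I+(\sigma)$ with $\sigma\in(I:\m)\setminus I$. Put $\mu'=\mu(I')$ and $t'=\dim\Soc(S/I')$. The sequence $0\to\C\to S/I\to S/I'\to0$ gives $t'\leq(t-1)+3$. The minimal resolution of $I'$ has ranks $\mu'$, $\mu'+t'-1$ and $t'$.

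The scheme $H_{n-1}\times\A^3$ is irreducible of dimension $3n$. Its universal ideal $\mathcal I$ is flat over $H_{n-1}$, so the minimal presentation of $I'$ lifts to a presentation of $\mathcal I$ near $(I',0)$. The nested Hilbert scheme $\PP(\mathcal I)$ is therefore locally cut out by $\mu'+t'-1$ equations in a $\PP^{\mu'-1}$-bundle over $H_{n-1}\times\A^3$. So it has dimension at least $3n-t'$ at $(I\subset I')$. The fiber of $\PP(\mathcal I)\to H_n$ over $I$ is a projective space of dimension $t-1$. Hence $\dim Z\geq3n-t'-(t-1)\geq3n-2t-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}(2)]
Keep $I'=I+(\sigma)$. If $\mu'=3$, then $I'=(f,g,h)$ and $I=(f,g)+\m h$ for suitable generators. Then $V(I)$ is the limit of $V(I')\sqcup\{p\}$ as $p$ tends to the origin along $V(f,g)$, so $I$ is smoothable. Thus $\mu'\geq4$.

The ideals of colength one in $I'$ form a projective space containing $I$, so they all lie in $Y$. A general one, $I''$, contains three general elements of $I'$. Hence $\mult I''=\mult I'$. For each $j$, the colength of the $j$-th power is upper semicontinuous on $Y$, so $\mult I\leq\mult I''$. By Rees's theorem, $\sigma\in J$.
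\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}(3)]
Let $f,g\in I$ be general. Let $\cO_C=S/(f,g)$, with normalization $\widetilde\cO_C$ and conductor $\mathfrak c$, and put $I_C=I\cO_C$.

Suppose that some $\varphi\in(\cO_C:I_C)$ is not in $\widetilde\cO_C$. For general $\epsilon$, the element $\psi=1+\epsilon\varphi$ has order at most zero on each branch and negative order on some branch. So $\psi I_C\subseteq\cO_C$ has colength less than $n$, and it defines a smoothable scheme. For a nonzerodivisor $h\in I_C$ we have $(h):I_C=(\psi h):\psi I_C$. Hence $I$ is smoothable by two links, a contradiction. Thus $(\cO_C:I_C)\subseteq\widetilde\cO_C$. Since $C$ is Gorenstein, dualizing gives $\mathfrak c\subseteq I_C$.

On a log resolution $\pi$ of $I$, the normalization of $C$ is the intersection of two general members of the free system $|-D|$. By adjunction, $\mathfrak c$ is the restriction of $\cO(K_\pi-2D)$ to this curve. Therefore
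\begin{equation}\label{eq:cond}
\cJ(J)\,J\,\cO_C\subseteq\mathfrak c\subseteq I_C,
\end{equation}
which proves the first assertion.

For the second, suppose that $\m^L\not\subseteq\cJ(J)$. Then $z^L\notin\cJ(J)$, so $z^L\notin\init\cJ(J)$. The restriction theorem \cite[Thm.~9.5.1]{Laz}, applied to the Gr\"obner degeneration, gives $\cJ(\init J)\subseteq\init\cJ(J)$. By Howald's theorem \cite{How}, the point $(1,1,L+1)$ is then not interior to the Newton polyhedron of $\init J$. So there are positive weights $(w_1,w_2,1)$ for which every monomial of $\init J$ has weight at least $w_1+w_2+L+1$. In the notation of \S\ref{subsec:gin},
\[
h(i,j)\geq L+1+(1-i)w_1+(1-j)w_2.
\]
Summing over the ten pairs with $i+j\leq3$ cancels $w_1$ and $w_2$, and gives $d\geq10(L+1)$.
\end{proof}

For the rest of the paper, $s$, $c$ and $\lambda$ denote the invariants of $J$ from \S\ref{subsec:gin}. The ideal $I$ also has order $s$. Put $K=n-d=\len J/I$. By part (2), $K\geq1$, and $t$ is the dimension of the socle of $J/I$.

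\begin{lemma}\label{lem:K}
We have $2n\leq\mult J$. If $\m^2\subseteq\cJ(J)$, then $K\leq\mu(J)-3$.
\end{lemma}

\begin{proof}
Let $Q=(f,g,h)\subseteq I$ be general, so that $\deg Q=\mult J$. The link $Q:I$ is nonsmoothable, so $\deg Q\geq2n$.

Now suppose that $\m^2\subseteq\cJ(J)$. By \eqref{eq:cond} and the inclusion $J\cO_C\subseteq h\widetilde\cO_C$, we have $(\m J)^2\subseteq Q$. So $\fa=\m J+Q$ satisfies $\fa\subseteq Q:\fa$. Hence $\deg Q\leq2\deg\fa=2(d+\mu(J)-3)$.
\end{proof}

Define
\[
\Phi=\dim(I\mid J)+2t-3K,\qquad\Psi=3d-\dim(J)-5.
\]
Since $\dim(I)=\dim(J)+\dim(I\mid J)$, Theorem~\ref{thm:minimal}(1) says exactly that
\begin{equation}\label{eq:star}
\Phi>\Psi.\tag{$*$}
\end{equation}
We will show that $\Phi\leq\Psi$ whenever $n\leq35$.

\section{Parameters of the integral closure}\label{sec:J}

The next lemma uses chains similar to those of \cite{Wat}.

\begin{lemma}\label{lem:two}
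If $J\subseteq J'\subseteq\m$, then $\dim(J\mid J')\leq2(d-\deg J')$. Hence
\[
\Psi\geq d+2\deg J'-\dim(J')-5.
\]
\end{lemma}

\begin{proof}
If $J\neq J'$, then some arc has $\ord J'<\ord J$. The leading coefficient along this arc is a functional on $J'$ whose kernel $J''$ contains $J$. This functional extends to a ring homomorphism on the fiber cone of $J'$. So $J''$ lies on a surface determined by $J'$, and $\dim(J''\mid J')\leq2$. Now induct on $d-\deg J'$.
\end{proof}

Let $J_s$ be the space of initial forms of degree $s$ of $J$. We apply the lemma to $J'=\m^s$. When $J_s$ has a common factor $q$, we also apply it to $J'=q\m^{s-\deg q}+\m^{s+1}$. This gives
\begin{equation}\label{eq:Psi}
\begin{array}{lll}
s=3:&\Psi\geq d+15,&\text{and }\Psi\geq d+24\text{ if }\deg q\geq2;\\
s=4:&\Psi\geq d+35,&\text{and }\Psi\geq d+43\text{ if }\deg q\geq1.
\end{array}
\end{equation}

\begin{lemma}\label{lem:wild}
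Let $s\in\{2,3\}$, and suppose that $\m^{s-2}\not\subseteq\cJ(J)$. If $s=2$, then $d\geq13$ and $\Psi\geq d+17$. If $s=3$, then $d\geq20$ and $\Psi\geq d+33$.
\end{lemma}

\begin{proof}
Blow up the origin. Let $E$ be the exceptional plane and $\widetilde J$ the weak transform of $J$. Suppose first that near each point of $E$, a general element of $\widetilde J$ is a unit or defines a smooth or du Val surface. Such a surface forms a canonical pair with the blow-up \cite[Thm.~5.34]{KM}. So every divisor $v$ over $\A^3$ centered at the origin, with discrepancy $k(v)$, satisfies $v(J)-k(v)\leq(s-2)v(\m)$. This gives $\m^{s-2}\subseteq\cJ(J)$, contrary to the hypothesis.

An isolated double point is du Val if its quadratic part has rank at least two. It is also du Val if its quadratic part is $\xi^2$ and its cubic part is not a cube modulo $\xi$. By Bertini's theorem, one of the following must therefore hold.
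\begin{enumerate}
\item[(a)] $\widetilde J$ has order at least two along a curve in $E$. This curve is a line, say $\ell=0$, because $s\leq3$.
\item[(b)] $\widetilde J\subseteq\m_p^3$ for some $p\in E$.
\item[(c)] $\widetilde J\subseteq(\xi^2,\eta^3)+\xi\m_p^2+\m_p^4$ for some $p\in E$ and some flag $\langle\xi\rangle\subset\langle\xi,\eta\rangle$ in $\m_p/\m_p^2$.
\end{enumerate}
In case (a), take $J'=\ell^2\m^{s-2}+\ell\m^s+\m^{s+2}$. It has $\dim(J')\leq2$, and its degree is $13$ for $s=2$ and $22$ for $s=3$.

In cases (b) and (c), dividing by an equation of $sE$ gives a surjection $\m^s\to\cO_p/\m_p^{s+1}$. For $s=3$, let $J'$ be the preimage of the displayed ideal. In case (b) it has degree $20$ and $\dim(J')\leq2$. In case (c) it has degree $22$ and $\dim(J')\leq5$. For $s=2$, let $J'$ be the preimage of $(\xi^2)+\m_p^3$, with $\xi$ arbitrary in case (b). It has degree $13$ and $\dim(J')\leq4$. Now apply Lemma~\ref{lem:two}.
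\end{proof}

\section{Linear syzygies and the parameters of $J/I$}\label{sec:syz}

\subsection{A Grassmannian bound}

Put $B_i=(I:\m^i)\cap J$ and $t_i=\len B_{i+1}/B_i$, so that $t_0=t$.

\begin{lemma}\label{lem:crude}
Let $c^+\geq\max(c,K-1)$ and $\mu^+=c^++s+1$. Then
\[
\dim(I\mid J)\leq\sum_it_i(\mu^+-t_i).
\]
In the last nonzero term, $\mu^+$ may be replaced by $c^++\mu(J_H)$.
\end{lemma}

\begin{proof}
Put $q_i=\mu((B_{i+1})_H)\leq s+1$ and $j_i=c(B_i)-c(B_{i+1})$. The annihilator of $B_i$ in $(B_{i+1}/\m B_{i+1})^*$ has dimension $t_i$. It meets the $q_i$-dimensional space of functionals that factor through the plane section in dimension $j_i$. By \eqref{eq:mu}, with $c_i=c^++\sum_{l>i}j_l$, we get
\begin{align*}
\dim(B_i\mid B_{i+1})&\leq j_i(q_i-j_i)+(t_i-j_i)(c_i+q_i-t_i)\\
&=t_i(c_i+q_i-t_i)-j_i(c_i+j_i-t_i).
\end{align*}
The sum over $i$ is at most
\[
\sum_it_i(c^++q_i-t_i)+\sum_ij_i(t_0+\dots+t_i-c^+-j_i).
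\]
The second sum is nonpositive because $K\leq c^++1$.
\end{proof}

If $\m^2J\subseteq I$, the lemma gives
\begin{equation}\label{eq:crude2}
\Phi\leq t(\mu^+-1-t)+r(\mu^+-3-r),\qquad r=K-t.
\end{equation}

\subsection{The syzygetic bound}

Let $V$ be a vector space of dimension two or three, and let $\n$ be the maximal ideal of the power series ring on $V$. Let $F$ be a finitely generated module, and put $N_0=F/\n F$, $N_1=\n F/\n^2F$ and $\mu=\dim N_0$. Suppose that $\dim N_1/zN_0\leq\beta$ for some $z\in V$. Suppose also that we are given maps $N_0\to N_0'$ and $N_1\to N_1'$, determined by $F$ and commuting with $V$, where $N'$ is a finitely generated torsion-free graded $\Sym V$-module. Let $N^0=\ker(N_0\to N_0')$ and $b=\dim N^0$.

For a submodule $G\supseteq\n^2F$ with quotient $M=F/G$, define
\[
\tau=\dim\Soc M,\qquad r=\len M-\tau,\qquad W=(\n M)^*\subseteq N_1^*,\qquad w=\dim W\leq\tau.
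\]
The image of the contraction $V\otimes W\to N_0^*$ has dimension $r$. Its annihilator $U\subseteq N_0$ is the image of $(G:\n)$. Let $U'$ be the image of $U$ in $N_0'$.

Let $\cR\subseteq V\otimes W$ be the kernel of the contraction, that is, the space of linear syzygies of $W$. Let $e$ be the rank of the $\Sym V$-module generated by $W$ with relations $\cR$, and put $\alpha=\dim\cR-(w-e)\geq0$.

\begin{prop}\label{prop:syz}
Suppose that $U'\neq0$, and put $g=1$. If $U'$ is a space of forms, and the pencil of its members through $\dim U'-2$ general points has no linear syzygy, we may put $g=2$ instead. Then
\[
\dim(G\mid F)\leq\tau(\mu-\tau-r+w)+e(\mu-r)+w(r+\beta-w)-g\alpha+\Lambda,
\]
where $\Lambda\leq\max\{v(b-e-v):0\leq v\leq r-e\}$.
\end{prop}

\begin{proof}
Let $U^0=U\cap N^0$ have dimension $u$, so that $b-r\leq u\leq b$. Put $k=\dim U'=\mu-r-u$. We choose $U^0$, then $W$, then $G$. The first choice involves at most $u(b-u)$ parameters.

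The space $W$ lies in $(N_1/VU^0)^*$, which has dimension at most $k+r+\beta$. It lies on the determinantal locus where the contraction has rank at most $r$. Inside the Grassmannian, the tangent space to this locus is the annihilator of
\[
\cR\cdot U\subseteq(W^\perp/VU^0)\otimes W.
\]
This space maps onto $\cR\cdot U'\subseteq N_1'\otimes W$. So $W$ involves at most $w(k+r+\beta-w)-\dim\cR\cdot U'$ parameters.

Embed $N'$ in a graded free module, and evaluate a general coordinate at a general point $p$. This functional kills a hyperplane $U''\subset U'$. It kills $\cR\cdot U''$, and it maps $\cR\cdot U'$ onto $\cR(p)\subseteq W$, which has dimension $w-e$. Repeat this until a $g$-dimensional subspace of $U'$ remains. That subspace has no linear syzygy, so its product with $\cR$ has dimension $g\dim\cR$. Hence $\dim\cR\cdot U'\geq(w-e)k+g\alpha$.

Finally, $G$ corresponds to a subspace of codimension $\tau$ in a space of dimension $\mu-r+w$ determined by $W$. Adding the three counts gives the formula with $\Lambda=u(b-u-e)$. To bound $\Lambda$, put $v=b-u-e$.
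\end{proof}

\subsection{Orders two and three}

Put $\nu=c+s$, and define
\begin{align*}
P_0&=\tau(\nu+1-\tau)+e(\nu-2-\tau-e),\\
P_1&=\tau(\nu+1-\tau)+e(\nu-1-\tau-e)+1,\\
P_2&=\tau(\nu+2-\tau)+e(\nu-1-\tau-e)-2.
\end{align*}

\begin{prop}\label{prop:low}
Let $s\in\{2,3\}$ and $\m^2J\subseteq I$. There are nonnegative integers $\tau,e,\alpha,b$ with
\[
\alpha\leq s-1,\qquad\tau+2e+\alpha\leq K,\qquad b\leq d-T(\lambda),
\]
such that $\Phi\leq P+\lfloor\max(b-e,0)^2/4\rfloor$. Here $P=P_0$ if $s=2$, and $P=P_\alpha$ if $s=3$.
\end{prop}

\begin{proof}
Choose a general $f\in I$, and then general coordinates. Comparing the number of choices of $f$ in $I$ and in $J$ gives $\dim(I\mid J)\leq K+\dim(I\mid J,f)$. The ring $S/(f)$ is free of rank $s$ over $R=\C[[y,z]]$. We apply Proposition~\ref{prop:syz} to the $R$-modules $F=J/(f)$ and $G=I/(f)$. Since $t\leq\tau$, we have $\Phi\leq\dim(G\mid F)-2r$.

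By \eqref{eq:full}, the $R$-socle of $S/J$ has dimension $c$. So $F$ has a minimal resolution $0\to R^c\to R^\nu\to F\to0$. Let $L$ be the linear part of this matrix. The module $F_H=J_H/(f)$ is free of rank $s$ over $\C[[y]]$. By \eqref{eq:full}, the kernel of $F/zF\to F_H$ is killed by $y$. So $N_1/zN_0\cong F_H/yF_H$, and we may take $\beta=s$. It also follows that $L$ has rank $c$ modulo $z$.

Let $N'$ be the cokernel of $L$ modulo torsion. By Kronecker's classification of pencils, $b$ is the degree of the greatest common divisor of the maximal minors of $L$, and $yN^0\subseteq zN^0$.

To bound $b$, degenerate $F$ to $\init J/(x^s)$. This module is the direct sum of the monomial ideals $(y^jz^{h(i,j)})_{0\leq j\leq\lambda_i}$ for $0\leq i<s$. Its bidiagonal presentation also has size $\nu\times c$, so it lifts to a minimal presentation of $F$. The maximal minors of its linear part have a greatest common divisor whose degree is the number of $(i,j)$ with $j<\lambda_i$ and $h(i,j)>\lambda_i-j$. By semicontinuity, $b\leq d-T(\lambda)$.

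The ideal $J_H$ is integral over $I_H$, but not over $(f)+yJ_H$. So some element of $I$ has nonzero image in $F_H/yF_H$. This shows that $U'\neq0$. It also shows that the kernel of $z$ on $W$ has dimension at most $s-1$.

Now apply Kronecker's classification to the pencil from $W$ to its $r$-dimensional image. There are $e$ blocks of shape $\C^j\to\C^{j+1}$ and $\alpha$ blocks of shape $\C^{j+1}\to\C^j$, all with $j\geq1$. The other blocks are square. Hence
\[
\alpha\leq s-1,\qquad w=r-e+\alpha,\qquad r\geq2e+\alpha.
\]
Proposition~\ref{prop:syz} with $g=1$ becomes
\[
\Phi\leq\tau(\nu+\alpha-\tau)+e(\nu-s+2\alpha-\tau-e)+\alpha(s-1-\alpha)+(s-2-\alpha)r+\Lambda.
\]
If $(s,\alpha)=(3,0)$, use $r=w+e\leq\tau+e$. In all other cases, use $r\geq2e+\alpha$.
\end{proof}

\subsection{Order four}

\begin{prop}\label{prop:four}
If $n\leq35$, $s=4$ and $d\leq28$, then $\Phi\leq\Psi$.
\end{prop}

\begin{proof}
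Put $a=d-20$, so that $\dim J_4\geq15-a\geq7$ and $K\leq15-a$. By \eqref{tab:T}, $c\leq11$. Put $\delta=1$ if $J_4$ has a common factor, and $\delta=0$ otherwise.
\begin{itemize}
\item If $\delta=0$, then $J_H$ contains $15-c$ independent quartics with no common factor. So $\m J_H=\m_H^5$ and $\mu(J)\leq15$. By Lemma~\ref{lem:K}, $K\leq12$.
\item If $\delta=1$, then the factor $q$ is linear, $c=11$, and $J_H=q\m_H^3+\m_H^5$. So $\mu(J)\leq16$, $a\geq5$ and $K\leq10$.
\end{itemize}
By \eqref{eq:Psi}, $\Psi\geq55+a+8\delta$.

We apply Proposition~\ref{prop:syz} over $S$ to $F=J$ and $G=I$. The maps to $N'$ take quartic and quintic terms. Then $\tau=t$ and $b\leq a+\delta$. By \eqref{eq:full}, $N_1/zN_0=\m J_H/\m^2J_H$, so we may take $\beta=6$.

\emph{Step 1: we may take $g=2$.} A system of quartics composed with a pencil has dimension at most $5$. So $J_4$ maps $\PP^2$ onto a surface, and its moving part has self-intersection $\Delta\geq\dim J_4-2\geq5$. Since $I$ is a reduction of $J$, the spaces $U'$ and $J_4$ generate the same line bundle on a resolution of the base locus. By Bertini's theorem, a general member of $U'$ has an irreducible moving part of degree $4-\delta$. A general member of the pencil in Proposition~\ref{prop:syz} is a general member of $U'$. So two such members have no common cubic factor, and hence no linear syzygy.

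\emph{Step 2: the integer $\gamma=r-w-2e$ is nonnegative, unless $\delta=1$ and $t\leq3$.} Consider the module generated by $W$ with relations $\cR$. Modulo $z$ it has rank at least $e$, so $r-\dim zW\geq2e$. Thus $\gamma\geq0$ if $z$ is injective on $W$. This injectivity holds if $VU$ spans $\m J_H/\m^2J_H$.

Suppose that $\delta=0$, and let $f_1,f_2,f_3\in U'$ be general. They define a map of degree $\Delta$ to $\PP^2$. If $\sum\ell_if_i=0$ were a linear syzygy, the fiber over a general point $(p_i)$ would lie on the line $\sum p_i\ell_i=0$. Since $\Delta\geq5$, this line would be a common component of a general pencil in the net, which is impossible. So the rank two syzygy bundle of the $f_i$, which has $c_1=-4$, is semistable. By the Grauert--M\"ulich theorem \cite{OSS}, it restricts to $\cO(-2)^2$ on a general line. Hence the $f_i$ generate all quintics on that line, as required.

Suppose that $\delta=1$. If the image of $U$ in $J_H/\m J_H$ has codimension at least two, then $c(B_1)\geq13$. By \eqref{tab:T}, $\deg B_1\geq32$, so $t\leq3$. If the image is everything, there is nothing to prove.

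In the remaining case, the image is the kernel of a functional $\phi$. Choose coordinates on the plane in which $q=x$. If $VU$ does not span, then there is a functional on $\m J_H/\m^2J_H$ of the form $\ell u\mapsto\ell(p)\phi(u)$, for some point $p\neq0$. If $x(p)\neq0$, then $\phi$ is evaluation of the quartic terms at $p$. If $x(p)=0$, then $\phi$ is a combination of the coefficients of $xy^3$ and $y^5$. So $\phi$ is the leading coefficient along a line, along a parabola $x=\epsilon y^2$, or along the cusp $x^2=y^3$. This contradicts the fact that $I_H$ is a reduction of $J_H$.

\emph{Step 3: the estimate.} Put $\xi=t+e$ and $\eta=r-e$, so that $\xi+\eta=K$. We have $w=e+\gamma+\alpha$ and $r=3e+2\gamma+\alpha$. Substituting in Proposition~\ref{prop:syz} gives, for some $0\leq v\leq\eta$,
\[
\Phi\leq\xi(14+\delta-\xi)+\eta+v(a+\delta-v)+\Theta,\qquad\Theta=e(\alpha-4)-\gamma(t-w+2).
\]
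If $v\leq1$, then
\[
\Phi-\Theta-a\leq\xi(13+\delta-\xi)+K\leq54+5\delta.
\]
If $v\geq2$, then $a\leq15-\xi-\eta$ and $\eta\geq v$ give
\[
\Phi-\Theta-a\leq\xi(15+\delta-v-\xi)+(17+\delta)v-2v^2-15.
\]
The maximum of the right side over the integers is attained at $(\xi,v)=(6,3)$. It is $54$ for $\delta=0$ and $63$ for $\delta=1$. So $\Phi\leq\Psi$ whenever $\Theta\leq0$.

If $\gamma\geq0$, then $12\geq K\geq w+r\geq4e+2\alpha$, which gives $\Theta\leq0$.

If $\gamma<0$, then $\delta=1$ and $w\leq t\leq3$. Since $r\geq\max(3e,1)$, we have $e<w$. For $e=2$ we get $(w,r)=(3,6)$ and $\Theta<0$. For $e\leq1$ the possibilities are
\[
(e,w,r)=(0,2,1),\ (0,3,1),\ (0,3,2),\ (1,2,3),\ (1,3,3),\ (1,3,4).
\]
Each has $\Theta\leq4$ and $\xi\leq4$. For $\xi\leq4$, both bounds above for $\Phi-\Theta-a$ are at most $57$. So $\Phi\leq61+a\leq\Psi$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:ci}}\label{sec:proof}

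\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $n\leq35$. Then $d\leq34$ and $K\leq35-d$, so $s\leq4$. Planar schemes are smoothable, so $s\geq2$. We contradict \eqref{eq:star} in each case, using \eqref{tab:T} to bound $c$ in terms of $d$.

\emph{Case 1: $s\in\{2,3\}$ and $\m^{s-2}\subseteq\cJ(J)$.} If $s=2$, then $I=J$ by Theorem~\ref{thm:minimal}(3), which is impossible. So $s=3$ and $\m J\subseteq I$. Then $I$ lies in a Grassmannian determined by $J$, and $\Phi\leq t(c+3-t)$.

For $c=6,7,8$, this is at most $20,25,30$, while $\Psi\geq25,29,32$ by \eqref{eq:Psi}. For $c=9,10,11$, it is at most $36,42,49$. For $c=12$ we have $t\leq4$, and it is at most $44$.

If $J_3$ has a common factor of degree at least two, then $\Psi\geq43,48,52,55$ for $c=9,10,11,12$. Otherwise $J_H$ has at least two independent initial cubics and four independent initial quartics. Then $\lambda_2=1$ and $\lambda_1\leq3$. This forces $d\geq22$ for $c=9$, $d\geq28$ for $c=10$, and $d\geq35$ for $c\geq11$. So $c\leq10$, and $\Psi\geq37,43$ for $c=9,10$.

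From now on, Lemma~\ref{lem:wild} applies whenever $s\leq3$.

\emph{Case 2: $d\geq30$.} Here $K\leq5$ and $\m^3J\subseteq I$, so at most three of the $t_i$ are nonzero. For $\mu^+\geq9$, Lemma~\ref{lem:crude} gives
\[
\Phi\leq K(\mu^+-3)+2t_0-\sum t_i^2\leq5(\mu^+-4).
\]
For $s=2$, take $\mu^+=13$; then $\Phi\leq45<47\leq\Psi$. For $s=3$, take $\mu^+=16$; then $\Phi\leq60<63\leq\Psi$. For $s=4$ and $d\leq31$, take $\mu^+=17$; then $\Phi\leq65\leq\Psi$. For $s=4$ and $d\geq32$, we have $K\leq3$, and $\mu^+=19$ gives $\Phi\leq49$.

In the remaining cases $d\leq29$. So $\m^2\subseteq\cJ(J)$ and $\m^2J\subseteq I$. If $s\leq3$, then Lemma~\ref{lem:K} gives $K\leq c+1$, so \eqref{eq:crude2} holds with $\mu^+=c+s+1$. We also use the following maxima of the quadratic functions in Proposition~\ref{prop:low}, taken over the integers allowed there.
\[
\begin{array}{c|ccccc}
(s,c)&(2,8)&(2,9)&(3,9)&(3,10)&(3,11)\\
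\text{bound on }K&\text{none}&\text{none}&\text{none}&10&7\\\hline
\max P&32&39&52&57&56\\
\max P\text{ when }e=0&&&47&54
\end{array}
\]
The correction $\lfloor\max(b-e,0)^2/4\rfloor$ is at most $b$ if $b\leq4$. If $b\leq6$, it is at most $b$ when $e\geq1$, and at most $b+3$ when $e=0$.

\emph{Case 3: $s=2$ and $d\leq29$.} Here $\Psi\geq d+17\geq30$ and $c\leq9$.
\begin{itemize}
\item If $c\leq6$, then \eqref{eq:crude2} gives $\Phi\leq25$. If $c=7$, it gives $\Phi\leq32<33\leq\Psi$.
\item If $c=8$ and $d\geq24$, then \eqref{eq:crude2} gives $\Phi\leq41\leq\Psi$.
\item If $c=8$ and $d\leq23$, then $b\leq2$, and $\Phi\leq34<38\leq\Psi$.
\item If $c=9$, then $b\leq d-25\leq4$, and $\Phi\leq39+b\leq\Psi$.
\end{itemize}

\emph{Case 4: $s=3$ and $d\leq29$.} Here $\Psi\geq d+33\geq53$ and $c\leq11$.
\begin{itemize}
\item If $c\leq8$, then \eqref{eq:crude2} gives $\Phi\leq50$.
\item If $c=9$ and $d\geq26$, then $K\leq9$, and \eqref{eq:crude2} gives $\Phi\leq59\leq\Psi$.
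\item If $c=9$ and $d\leq25$, then $b\leq d-19\leq6$, and $\Phi\leq52+b\leq\Psi$.
\item If $c=10$, then $K\leq10$. This is clear for $d\geq25$. For $d=24$ we have $\lambda=(5,3,2)$ and $h(i,j)=\lambda_i-j$. So $\init J$ contains $(x^3,xy^3,xz^3,y^5,z^5)$, which has multiplicity $49+18=67$ by the volume formula. Since $\mult J\leq\mult\init J$, Lemma~\ref{lem:K} gives $n\leq33$. Now $b\leq d-24\leq5$, and $\Phi\leq57+b\leq\Psi$.
\item If $c=11$, then $d\geq28$, $K\leq7$ and $b\leq1$. So $\Phi\leq57<61\leq\Psi$.
\end{itemize}

\emph{Case 5: $s=4$ and $d\leq29$.} By Proposition~\ref{prop:four}, we may assume that $d=29$. Then $K\leq6$ and $c\leq12$. If $J_4$ has a common factor, then \eqref{eq:crude2} with $\mu^+=17$ gives $\Phi\leq72\leq\Psi$.

Suppose that $J_4$ has no common factor. If $c=12$, then $\lambda=(5,4,2,1)$ and $x^2z^2\in\init J$. By \eqref{eq:full}, the ideal $(J:\m^2)=(J:z^2)$ then contains an element of order two. The multiples of its initial form give all three quartics of $J_H$. So $J_4$ has a common factor on a general line, and hence has a common factor, a contradiction. Thus $c\leq11$ and $c+\mu(J_H)=15$. Lemma~\ref{lem:crude} now gives
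\[
\Phi\leq t(15-t)+r(12-r)\leq64\leq\Psi,
\]
since $t+r\leq6$.

In every case $\Phi\leq\Psi$, contradicting \eqref{eq:star}. Hence $n\geq36$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ci}]
Work at one point of the support. The subscheme and its link in the complete intersection have total degree at most $71$, so one of them has degree at most $35$. That one is smoothable by Theorem~\ref{thm:main}, and therefore so is the other.
\end{proof}

\begin{remark}\label{rem:limit}
The number $35$ comes from our upper bounds and not from a candidate counterexample. Sharper estimates for $\dim(I\mid J)$ may improve it. They cannot close the whole gap. The homogeneous ideals with Hilbert function $(1,3,6,10,15,21,10)$, together with their translates, form a family of dimension $183$ in $H_{66}$. A general member has $t=10$, so Theorem~\ref{thm:minimal}(1) does not exclude this family as a component, although it is smoothable by \cite[Prop.~1.2]{DJNT}. Reaching $n=77$ by this route would require a better lower bound. It is not known whether a component of $H_n$ can have dimension less than $3n$ \cite[Problem IV]{Jel}.
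\end{remark}

\end{document}
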